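\documentclass[11pt]{amsart}
\usepackage{fullpage,hyperref,amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{innerthm}{Theorem}
\newenvironment{refthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\cs}{cs}
\newcommand{\St}{\mathrm{St}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A sharp quantitative Smale--Hirsch theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We determine, up to a factor depending only on $n$, the least curvature of a
  bilipschitz immersion in any regular homotopy class of immersions of a manifold
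  of bounded geometry in $\R^n$. It is the size of the Euler and Chern--Simons
  forms of the class. In odd codimension $c$, we deduce that regular homotopies
  never need to increase curvature by more than a constant factor, and that the
  worst-case curvature needed to immerse an $m$-manifold of volume $V$ is bounded
  when $m\leq 2c+1$, of order $V^{1/(m-1)}$ when $m=2c+2$, and exponential in $V$
  when $m\geq 2c+3$.
\end{abstract}
\maketitle

\section{Introduction}

The theorem of Smale and Hirsch \cite{Smale,Hirsch} tells us which immersions of
a manifold $M^m$ in $\R^n$ exist. It does not tell us how sharply they have to
bend. Questions of this kind make up Gromov's program of quantitative topology
\cite{GrQ}. In particular, he asks for the least curvature in a regular homotopy
class \cite[\S1.1]{GrC}, and about the topology of the space of immersions whose
curvature is below a given bound \cite{GrL}.

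Manin and Weinberger \cite{MW} showed that the answer can be enormous. Say that a
complete connected Riemannian manifold has \emph{bounded geometry} if its
sectional curvatures lie in $[-1,1]$ and its injectivity radius is at least $1$.
They consider the least number $F_{m,c}(V)$ such that every $m$-manifold of
bounded geometry and volume at most $V$ which immerses in $\R^{m+c}$ does so with
bilipschitz constant and second derivative at most $F_{m,c}(V)$. Using Hilbert's
tenth problem, they prove that this function has no computable upper bound when
$c$ is even and $m\geq 4c$. In odd codimension and in the metastable range they
show that immersibility is decidable, but their algorithms give no estimate of
the geometry.

In this paper we find the least curvature, up to a dimensional constant, for
every manifold of bounded geometry, every positive codimension and every regular
homotopy class. Chern--Weil theory attaches certain differential forms to an
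immersion, and if these forms are forced to be large, then so is the curvature.
We show that this is the only constraint.

\subsection{Curvature vs.~stretching}

The problem depends on keeping the metric under control. If arbitrary stretching
is allowed, then Gromov \cite[1.1.G]{GrC} has shown that every regular homotopy
class can be realized in a ball with curvature bounded in terms of the dimension
and the radius. At the other extreme, smooth isometric immersions of low
codimension usually do not exist even locally. In between are conformal
immersions, which Chern and Simons \cite{CS} obstructed using the forms that
appear below. A quantitative local $h$-principle for immersions is used by Guth
in \cite{GuthA}.

Like \cite{MW}, we allow bounded stretching. An immersion $f$ is
\emph{$\lambda$-bilipschitz} if $\lambda^{-1}|v|\leq|df(v)|\leq\lambda|v|$ for all
tangent vectors $v$. Its \emph{curvature} is
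\[\curv f=\sup|\nabla df|.\]
This measures the acceleration in $\R^n$ of unit speed geodesics of $M$. We write
$\kappa[f]$ for the infimum of the curvatures of the smooth $2$-bilipschitz
immersions regularly homotopic to $f$.

\subsection{Summary of results}

Throughout, $m\geq2$, $c\geq1$ and $n=m+c$. If $M$ immerses in $\R^n$ and $2k>c$,
then the dual Pontryagin form $\bar p_k$ of $M$ is exact. An immersion $f$
provides a primitive $\theta_k$, whose class modulo exact forms is invariant under
regular homotopy. For odd $c\geq3$, set
\[\size[f]=\max_k\,\inf_b\,\lVert\theta_k+db\rVert_\infty^{1/(4k-1)}.\]
For odd-dimensional hypersurfaces there is one more form, which records the degree
of the Gauss map. For even $c$ we also include the normal Euler form $\eps$ and a
primitive of $\bar p_{c/2}-\eps^2$. The full definition is in \S\ref{S:systems}.

\begin{refthm}{\ref{main}}
  There is a constant $C=C(n)$ such that for every immersion $f:M\to\R^n$ of a
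  manifold of bounded geometry,
  \[C^{-1}(1+\size[f])\leq 1+\kappa[f]\leq C(1+\size[f]).\]
\end{refthm}

The manifold need not be compact, orientable or simply connected, and the constant
does not depend on it. In odd codimension the size is given by a convex problem.
As a result, the curvature functional has no deep wells.

\begin{refthm}{\ref{families}}
  Let $M$ be closed and of bounded geometry, let $c$ be odd, and let $j,L\geq1$.
  Suppose that a smooth family of immersions $M\to\R^n$ parametrized by $D^j$
  consists, over $\partial D^j$, of $2$-bilipschitz immersions of curvature at
  most $L$. Then it can be deformed rel boundary to a family of $3$-bilipschitz
  immersions of curvature at most $C(n,j)L$.
\end{refthm}

The case $j=1$ is a linear bound on the curvature needed for a regular homotopy.
This applies to hypersurfaces, whereas for \emph{isotopies} of embedded
hyperspheres of high dimension Nabutovsky \cite{Nab} showed that there is no
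computable bound on the loss of thickness.

Finally, we return to the question of \cite{MW}. Let $K_{m,c}(V)$ be the supremum
of $1+\inf_f\kappa[f]$ over closed $m$-manifolds of bounded geometry and volume at
most $V$ which immerse in $\R^{m+c}$. For closed manifolds, the proof of Theorem
\ref{main} shows that $F_{m,c}/2\leq K_{m,c}\leq CF_{m,c}^2$. Let $\alpha(m)$ be
the number of ones in the binary expansion of $m$.

\begin{refthm}{\ref{growth}}
  As $V\to\infty$, the function $K_{m,c}(V)$ behaves as follows.
  \begin{description}
  \item[$c$ odd, $m\leq 2c+1$] It is bounded.
  \item[$c$ odd, $m=2c+2$] It is $\Theta(V^{1/(m-1)})$.
  \item[$c$ odd, $m\geq 2c+3$] It is $e^{\Theta(V)}$.
  \item[$c$ even, $m<c+\alpha(m)$] It is bounded.
  \item[$c$ even, $c+2\log_2c+5\leq m\leq 2c-1$] It is $e^{\Theta(V)}$.
  \end{description}
\end{refthm}

Thus the growth is determined in every odd codimension. In particular, every
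closed manifold of bounded geometry immerses in $\R^{2m-\alpha(m)+1}$ with
curvature bounded in terms of $m$ alone. In the last line, the upper bound needs
only $m\leq2c-1$ and the lower bound only $m\geq c+2\log_2c+5$.

For even $c$, we have not determined the worst-case growth when
$\alpha(m)\leq m-c<2\log_2c+5$, or when $2c\leq m<4c$, except where the result of
\cite{MW} applies. Theorem \ref{main} holds in these ranges too. We do not treat
embeddings.

\subsection{Methods}

The upper bound in Theorem \ref{main} is proved in two steps. The first turns
bounded forms into a Lipschitz bundle monomorphism $TM\to\R^n$. We start with an
uncontrolled monomorphism and pull it towards the forms one skeleton at a time,
rounding real periods to a lattice. This method is due to Guth \cite{GuthQ},
following \cite{FW,CDMW}, and was developed by Manin \cite{Plato} into the
\emph{shadowing principle} for maps to a fixed simply connected complex. An
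extension to sections of fibrations is proposed in the introduction of
\cite{Plato}. We need such a statement, with twisted coefficients and constants
independent of the base, and we prove it directly for Stiefel bundles. For results
related to Theorem \ref{families} about spaces of Lipschitz maps, see \cite{BMW}.

The second step turns a Lipschitz monomorphism into an immersion at a constant
cost. We shrink the monomorphism until it is negligible, and then restore the
metric by adding the corrugations of Nash and Kuiper \cite{Nash,Kuiper}. The sum
of the corrugations is the immersion. The use of corrugations to prove the
Smale--Hirsch theorem goes back to Gromov's convex integration \cite{PDR}.

\section{Characteristic forms}

Here we define the invariants and relate them to the homotopy groups of the
Stiefel manifold. From now on $M$ has bounded geometry, $g$ is its metric, and
$\lVert\cdot\rVert$ is the supremum norm. The letter $C$ denotes constants which
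depend only on $n$ and on any parameters indicated.

\subsection{Standard tools}

On a simplicial complex we use Whitney's \emph{flat forms} \cite{Whitney}: on each
simplex, a bounded measurable form with bounded exterior derivative, compatibly
with restriction to faces. These form a differential graded algebra which computes
real cohomology. They pull back under Lipschitz maps and satisfy Stokes' theorem;
see also \cite[\S6]{BM}.

\begin{prop}\label{tools}
  \begin{enumerate}[(a)]
  \item For every $\eta>0$ there is an $r_0(n,\eta)>0$ such that every point of
    $M$ is the center of a coordinate ball of radius $r_0$ in which
    $|g_{ij}-\delta_{ij}|\leq\eta$ and $|\partial g_{ij}|\leq C(\eta)$ \cite{JK}.
  \item $M$ has a triangulation which is $C$-bilipschitz to the metric in which all
    simplices are regular with unit edges \cite{Bow}. We may assume that each
    simplex lies in a chart as in (a), for a fixed small $\eta$. If $M$ has volume
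    $V$, there are at most $CV$ simplices.
  \item The derivative is a weak homotopy equivalence from the space of immersions
    $M\to\R^n$ to the space of bundle monomorphisms $TM\to\R^n$ \cite{Hirsch,PDR}.
  \item Let $D$ be a unit simplex, or the product of one with $I=[0,1]$. Let
    $\beta$ be a closed form on $D$ and $b$ a primitive of $\beta|_{\partial D}$.
    If $\deg\beta=\dim D$, assume that $\int_D\beta=\int_{\partial D}b$. Then $b$
    extends to a primitive of $\beta$ of norm at most
    $C(\dim D)(\lVert\beta\rVert+\lVert b\rVert)$.
  \end{enumerate}
\end{prop}
\begin{proof}
  To make the simplices in (b) small, triangulate a fixed dilate of $M$. For (d),
  which is a quantitative Poincar\'e lemma as in \cite[\S2.2]{Plato}, extend $b$
  radially, with a cutoff, to a form $\tilde b$. Then $\beta-d\tilde b$ represents
  zero in $H^*(D,\partial D;\R)$. Flat forms on $(D,\partial D)$ are a complex of
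  Banach spaces with finite-dimensional cohomology, so the open mapping theorem
  gives a relative primitive with the required bound.
\end{proof}

\subsection{Forms on the Stiefel bundle}

Let $\pi:E\to M$ be the bundle of linear isometric maps $T_xM\to\R^n$. Its fiber
is $\St=SO(n)/SO(c)$, a connected simple space. The Levi-Civita connection gives
$E$ a metric, and over each of our charts $E$ is uniformly bilipschitz to a
product. An immersion $f$ determines the section
$\sigma_f=df\circ(df^*df)^{-1/2}$, which satisfies
\begin{equation}\label{polar}
  |\nabla\sigma_f|\leq C\,|df^{-1}|\,|\nabla df|.
\end{equation}

Over $E$, the trivial bundle $\R^n$ splits as $\pi^*TM\oplus\nu$. Let $\nabla^\nu$
be the projection to $\nu$ of the trivial connection $d$, and let $\nabla^\oplus$
be its direct sum with the Levi-Civita connection. Write $\cs(\nabla^0,\nabla^1)$
for the Chern--Simons form of the total Pontryagin form $p$, so that
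$d\cs(\nabla^0,\nabla^1)=p(\nabla^1)-p(\nabla^0)$. It is additive modulo exact
forms. Let $\bar p=p(TM)^{-1}$; we use the same symbol for its pullbacks. Set
\[T=\bar p\wedge\cs(\nabla^\oplus,d),\qquad\text{so that}\qquad
dT=\bar p-p(\nabla^\nu).\]
The \emph{characteristic forms} on $E$ are the following.
\begin{itemize}
\item If $c$ is even, the Euler form $e$ of $\nabla^\nu$. It is closed, has degree
  $c$, and is twisted by the orientation bundle of $M$.
\item For $c\leq2k<n$, the component $T_k$ of $T$ in degree $4k-1$. It satisfies
  \[dT_k=\bar p_k\quad\text{if }2k>c,\qquad dT_k=\bar p_k-e^2\quad\text{if }2k=c.\]
\item If $c$ is odd and $n$ is even, the Chern--Simons form $G$ of the Euler form
  for the pair $(\nabla^\oplus,d)$. It has degree $n-1$, and it is closed because
  $\nabla^\oplus$ has a summand of odd rank.
\end{itemize}
These forms have norm at most $C$, since the same is true of $\nabla^\oplus-d$ and
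of the curvature of $\nabla^\oplus$. They do not change when $g$ is multiplied by
a constant.

\subsection{Systems and their size}\label{S:systems}

Let $X$ be a complex with a Lipschitz map to $M$. By a \emph{section over $X$} we
mean a lift to $E$ which is Lipschitz on each simplex. A \emph{system through
degree $r$} on $X$ consists of a form $\theta_\omega$ for each characteristic form
$\omega$ of degree at most $r$. These must have the same degrees and twisting as
the $\omega$ and satisfy the same differential equations. Every section $\sigma$
has a system $(\sigma^*\omega)$.

A \emph{gauge} is a collection of forms $b_\omega$ of degree $\deg\omega-1$.
Writing $\eps=\theta_e$ and $a=b_e$, we let it act on systems by
\begin{equation}\label{gauge}
  \theta_\omega\mapsto
  \begin{cases}
    \theta_\omega+db_\omega-2\eps\wedge a-a\wedge da&\text{if }\omega=T_{c/2},\\
    \theta_\omega+db_\omega&\text{otherwise.}
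  \end{cases}
\end{equation}
Two systems related in this way are \emph{equivalent}. This is an equivalence
relation, since acting by $a$ and then by $a'$ differs from acting by $a+a'$ by
the exact form $d(a\wedge a')$.

For an immersion $f$, define
\[\size_r[f]=\inf\,\max_\omega\,\lVert\theta_\omega\rVert^{1/\deg\omega},\]
where the infimum is over systems through degree $r$ on $M$ which are equivalent
to that of $\sigma_f$. An empty maximum is zero. We set $\size[f]=\size_m[f]$. By
the next lemma, these numbers depend only on the regular homotopy class.

Let $x=\sum x_k$ be the closed form on $SO(n)$ for which
$\gamma^*x=\cs(d,\gamma^{-1}\circ d\circ\gamma)$ for all maps $\gamma$ to $SO(n)$.
For even $n$, define $y$ in the same way using the Euler form. Then $x_k$ and $y$
represent the suspensions of the Pontryagin and Euler classes.

\begin{lem}\label{invariance}
  Let $X$ be a manifold mapping smoothly to $M$.
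  \begin{enumerate}[(i)]
  \item The two ends of a smooth system on $X\times I$ are equivalent. In
    particular, homotopic smooth sections have equivalent systems.
  \item For a smooth section $\sigma$ and a smooth map $\gamma:X\to SO(n)$, the
    system of $\gamma\sigma$ is equivalent to the one obtained from that of
    $\sigma$ by adding $\bar p\wedge\gamma^*x$ to $\sigma^*T$ and $\gamma^*y$ to
    $\sigma^*G$.
  \end{enumerate}
\end{lem}
\begin{proof}
  For (i), note that if the differential of a form on $X\times I$ is pulled back
  from $X$, then its two ends differ by an exact form. This handles all the forms
  but $\theta=\theta_{T_{c/2}}$. Write $\eps=\eps_0+dA$, where $\eps_0$ is pulled
  back from $X\times0$ and $A$ vanishes there. Then
  $\theta+2\eps_0\wedge A+A\wedge dA$ has differential $\bar p_{c/2}-\eps_0^2$.
  Comparing its ends gives \eqref{gauge} with $a=A|_{X\times1}$.

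  For (ii), conjugation by $\gamma$ turns the connection $\nabla^\oplus$ of
  $\gamma\sigma$ into a connection $\nabla'$ which differs from that of $\sigma$
  only on the summand $\nu$. Modulo exact forms,
  \[(\gamma\sigma)^*T=\bar p\wedge\cs(\nabla',\gamma^{-1}\circ d\circ\gamma)
  =\bar p\wedge\cs(\nabla',d)+\bar p\wedge\gamma^*x,\]
  and similarly for $G$. Our formulas produce a system from any metric connection
  on $\nu$. Applying (i) to a path of such connections finishes the proof.
\end{proof}

\subsection{Homotopy groups of the fiber}

Let $r_j$ be the number of characteristic forms of degree $j$. Define
$h_j:\pi_j(\St)\to\R^{r_j}$ by integrating these forms over a representative
$\sigma:S^j\to\St$, with one exception. For $T_{c/2}$ we use the Hopf integral
\[\int_{S^{2c-1}}\sigma^*T_{c/2}+a\wedge da,\qquad\text{where }da=\sigma^*e.\]
This does not depend on $a$, which is unique up to an exact form. It is a homotopy
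invariant because the integrand is closed on any homotopy. The maps $h_j$ are
homomorphisms.

\begin{lem}\label{fiber}
  Suppose that $c$ is odd or $j\leq m$. Then $h_j$ has finite kernel, and its image
  is a lattice of full rank in $\R^{r_j}$.
\end{lem}
\begin{proof}
  The group $\pi_j(\St)$ is finitely generated, so we must show that $h_j$ is an
  isomorphism on $\pi_j(\St)\otimes\R$. Recall that $\pi_*(SO(n))\otimes\R$ is dual
  to the span of the $x_k$ with $2k<n$, together with $y$ if $n$ is even. The image
  of $\pi_*(SO(c))\otimes\R$ is the annihilator of $y$ and of the $x_k$ with
  $2k\geq c$. By Lemma \ref{invariance}(ii), applied to a constant section, the
  composition of $h_j$ with $\pi_j(SO(n))\to\pi_j(\St)$ is evaluation of exactly
  these classes. (When $c$ is even, $y$ has degree greater than $m$ and does not
  occur.)

  If $c$ is odd, $\pi_*(SO(c))\otimes\R$ injects into $\pi_*(SO(n))\otimes\R$, and
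  we are done by the exact sequence of the fibration. If $c$ is even, there is a
  one-dimensional kernel in degree $c-1$, detected by the Euler class. It
  contributes one further generator, in $\pi_c(\St)$, on which $e$ is nonzero.
\end{proof}

\section{The least curvature}

\begin{thm}\label{main}
  Let $f:M\to\R^n$ be an immersion of a manifold of bounded geometry.
  \begin{enumerate}[(i)]
  \item We have $\size[f]\leq C(1+\lVert df^{-1}\rVert\curv f)$.
  \item If $\size[f]$ is finite, then for every $\lambda>1$ there is a smooth
    $\lambda$-bilipschitz immersion regularly homotopic to $f$ with curvature at
    most $C(\lambda)(1+\size[f])$.
  \item If $\size_{m-1}[f]$ is finite, then there is a smooth $2$-bilipschitz
    immersion, perhaps in another class, with curvature at most
    $C(1+\size_{m-1}[f])$.
  \end{enumerate}
  In particular, $1+\kappa[f]$ and $1+\size[f]$ agree up to a factor depending only
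  on $n$.
\end{thm}

The homotopy-theoretic part of the proof is the following statement.

\begin{prop}\label{rounding}
  Let $(X,A)$ be a simplicial pair of dimension $d$ with unit simplices. Suppose
  given a $B$-Lipschitz map $X\to M$ which takes each simplex into a chart. Let
  $r\in\{d-1,d\}$, with $r\leq m$ if $c$ is even. Let $\sigma$ be a section over
  $X$ which is $B$-Lipschitz on $A$. Suppose that its system through degree $r$ is
  obtained from a system $(\theta_\omega)$ of norm at most $B$ by a gauge which
  vanishes on $A$.

  Then there is a $C(B,d)$-Lipschitz section which agrees with $\sigma$ on $A$. If
  $r=d$, it can be chosen homotopic to $\sigma$ rel $A$.
\end{prop}

Note that no bound is assumed on the gauge, or on $\sigma$ outside $A$.

\begin{proof}
  We consider only characteristic forms of degree at most $r$, and ``bounded'' will
  mean bounded in terms of $n$, $B$ and $d$. Pull the $\theta_\omega$ back to
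  $X\times I$. For a section $\tau$ over part of $X\times I$, set
  \[\rho_\omega=\tau^*\omega-\theta_\omega\quad(\omega\neq T_{c/2}),\qquad
  \rho_{T_{c/2}}=\tau^*T_{c/2}-\theta_{T_{c/2}}+2\eps\wedge a+a\wedge da.\]
  The last form is defined once we have a primitive $a$ of $\rho_e$. All the
  $\rho_\omega$ are closed. A gauge taking $(\theta_\omega)$ to the system of $\tau$
  is the same thing as a choice of primitives $b_\omega$ of the $\rho_\omega$, with
  $b_e=a$. We call this a gauge for $\tau$.

  Over a simplex $\Delta$ of $X$, sections are maps to $\St$. If $S$ is a $j$-sphere
  mapping to $\Delta$ and $\tau$ is a section over $S$, then
  \begin{equation}\label{period}
    \Bigl(\int_S\rho_\omega\Bigr)_{\deg\omega=j}=h_j([\tau]).
  \end{equation}
  Indeed, a contraction of $\Delta$ gives a homotopy of $\tau$ into a single fiber.
  The form $a$, if it is needed, extends over this homotopy. The integrals do not
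  change, by Stokes' theorem. At the end the $\theta_\omega$ pull back to zero and
  we have the definition of $h_j$.

  We construct a section $\tau$ and a gauge for it on $X\times I$ by induction on
  skeleta. On $X\times0$ they are given. On $A\times I$ we use the constant homotopy
  and the zero gauge. The inductive hypothesis is that on $X^{(j-1)}\times1$ the
  Lipschitz constant of $\tau$ and the norms of the $b_\omega$ are bounded. Over the
  vertices we again use the constant homotopy and the zero gauge.

  Let $\Delta$ be a $j$-simplex not in $A$, with $1\leq j\leq r$. Write
  \[U=\Delta\times0\cup\partial\Delta\times I,\qquad\Delta'=\Delta\times1.\]
  Everything is already defined on $U$ and bounded on $\partial U=\partial\Delta'$.

  \subsubsection*{The section on $\Delta'$}
  The map $\tau|_{\partial\Delta'}$ is nullhomotopic, since it extends over $U$.
  Therefore it has an extension over $\Delta'$ with bounded Lipschitz constant. To
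  see this, use the Arzel\`a--Ascoli theorem to choose a fine finite net among the
  nullhomotopic maps $\partial\Delta'\to\St$ with the given Lipschitz bound. Fix a
  Lipschitz extension of each of its members, and join our map to a nearby one by
  short geodesics.

  We now have a section over $\partial(\Delta\times I)$, representing a class
  $\zeta\in\pi_j(\St)$. If $c$ is even and $j=2c-1$, extend $a$ to a bounded
  primitive of $\rho_e$ on $\Delta'$ using Proposition \ref{tools}(d); there is no
  obstruction since $j\neq c$. By \eqref{period} and Stokes' theorem on $U$, the
  coordinates of $h_j(\zeta)$ are, up to sign,
  \begin{equation}\label{defect}
    \int_{\Delta'}\rho_\omega-\int_{\partial\Delta'}b_\omega,\qquad\deg\omega=j.
  \end{equation}
  These numbers are bounded. By Lemma \ref{fiber}, $\zeta$ lies in a finite set
  which depends only on $n$, $B$ and $d$. Hence we can subtract $\zeta$ inside
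  $\Delta'$ while keeping the Lipschitz constant bounded. After this, $\zeta=0$.

  \subsubsection*{The gauge on $\Delta'$}
  For $\deg\omega\leq j$, extend $b_\omega$ to a bounded primitive of $\rho_\omega$
  on $\Delta'$, beginning with $a$. Proposition \ref{tools}(d) allows this, since
  the only obstructions are the numbers \eqref{defect}, which now vanish. For
  $\deg\omega>j+1$, the form $b_\omega$ is zero on $\Delta'$ for reasons of degree.

  It remains to treat $\deg\omega=j+1$. Since $\zeta=0$, we can extend $\tau$ over
  $\Delta\times I$. If $c$ is even and $j+1=2c-1$, extend $a$ as well. Define
  $b_\omega$ on $\Delta'$ to be the constant multiple of the volume form for which
  \begin{equation}\label{balance}
    \int_{\partial(\Delta\times I)}b_\omega=\int_{\Delta\times I}\rho_\omega.
  \end{equation}
  These constants may be very large. However, we are free to change $\tau$ in the
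  interior of $\Delta\times I$ by any $\xi\in\pi_{j+1}(\St)$. By \eqref{period},
  applied to the double of $\Delta\times I$, this changes the right side of
  \eqref{balance} by $h_{j+1}(\xi)$. Since the image of $h_{j+1}$ is a lattice of
  full rank, a suitable $\xi$ makes all the constants bounded.

  Finally, extend the gauge over the interior of $\Delta\times I$, again beginning
  with $a$. The only condition is \eqref{balance}, and no bound is needed. This
  completes the inductive step.

  If $r=d$, then $\tau$ is the required homotopy. If $r=d-1$, then on each
  $d$-simplex we just take the bounded extension over $\Delta'$ constructed at the
  start of the step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
  The characteristic forms are bounded on $E$. So by \eqref{polar},
  \begin{equation}\label{lower}
    \lVert\sigma_f^*\omega\rVert\leq C(1+\lVert df^{-1}\rVert\curv f)^{\deg\omega},
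  \end{equation}
  which proves (i).

  For (ii), let $L=1+\size[f]$. The metric $L^2g$ still has bounded geometry, and in
  this metric the system of $\sigma_f$ is equivalent to one of norm at most $1$.
  Triangulate $(M,L^2g)$ and apply Proposition \ref{rounding} with $r=m$. We get a
  $C$-Lipschitz section $\sigma$ homotopic to $\sigma_f$.

  Now fix a small $\delta>0$. Apply Proposition \ref{corrugation} below to
  $(M,L^2g)$, with $\ph=\delta\sigma$, $s=\sqrt{1-\delta^2}$ and $\eta=\delta$. It
  gives a smooth map $u:M\to\R^n$ with $|\nabla du|\leq C(\delta)$, such that
  $\delta\sigma+du$ is isometric up to an error $\delta$ and is homotopic to
  $\sigma$ through monomorphisms. If $\delta$ is small enough in terms of $\lambda$,
  the term $\delta\sigma$ can be removed by a linear homotopy of monomorphisms, and
  $u$ is $\lambda$-bilipschitz. By Proposition \ref{tools}(c), $u$ is regularly
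  homotopic to $f$. The map $u/L$ is then a $\lambda$-bilipschitz immersion of
  $(M,g)$ with curvature at most $C(\lambda)L$.

  Part (iii) is proved in the same way, with $r=m-1$.
\end{proof}

\begin{ex}
  Consider an immersion of the round $S^3$ with Smale invariant $\Omega$. In $\R^4$,
  all the forms have degree $3$, so $\kappa$ grows like $|\Omega|^{1/3}$. In $\R^5$,
  a system is a pair $(da,\theta)$, and its equivalence class is determined by
  $\int\theta+a\wedge da$. Systems of size $L\geq1$ realize a range of values of
  order $L^4$, so $\kappa$ grows like $|\Omega|^{1/4}$.
\end{ex}

\section{Applications}

\subsection{Regular homotopies}

\begin{thm}\label{families}
  Let $M$ be closed, let $c$ be odd, and let $j,L\geq1$. Let $f_t:M\to\R^n$,
  $t\in D^j$, be a smooth family of immersions such that $f_t$ is $2$-bilipschitz
  and $\curv f_t\leq L$ for $t\in\partial D^j$. Then the family is homotopic rel
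  $\partial D^j$ to a family of $3$-bilipschitz immersions of curvature at most
  $C(j)L$.
\end{thm}
\begin{proof}
  By rescaling, we may assume that $L=1$. Identify $D^j$ radially with a cube $D$
  centered at the origin. The sections $\sigma_t=\sigma_{f_t}$ form a section
  $\sigma$ over $M\times D$.

  Fix $t_0\in\partial D$ and a characteristic form $\omega$. Since $c$ is odd,
  $d\omega$ is pulled back from $M$. Integrating along a contraction of the disk to
  $t_0$ gives a Lipschitz family of smooth forms $B_t$ on $M$ with
  $\sigma_t^*\omega=\sigma_{t_0}^*\omega+dB_t$. For $t\in\partial D$ and
  $0\leq z\leq1$, set $b_{zt}=B_{zt}-zB_t$. This defines a form $b$ on $M\times D$
  which vanishes on $M\times\partial D$. The restriction of $\sigma^*\omega-db$ to
  the slice $M\times\{zt\}$ is
  \[(1-z)\sigma_{t_0}^*\omega+z\sigma_t^*\omega,\]
  which has norm at most $C$ by \eqref{lower}.

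  Now dilate $D$ to a cube of very large integer side. All the remaining components
  of $\sigma^*\omega-db$ become small, as do the derivatives of $\sigma$ in the
  directions of $D$. Triangulate $M\times D$ by subdividing products of simplices and
  unit cubes. By Proposition \ref{rounding}, $\sigma$ is homotopic rel
  $M\times\partial D$ to a $C(j)$-Lipschitz section $\sigma'$.

  Attach two successive collars to $D$ and fix a small $\delta>0$. On the enlarged
  disk define monomorphisms $\ph$, numbers $s$ and maps $v:M\to\R^n$ by
  \[\begin{array}{llll}
    \text{on }D: & \ph=\delta\sigma'_t, & s=\sqrt{1-\delta^2}, & v=0;\\
    \text{first collar, }0\leq z\leq1: & \ph=\delta((1-z)\sigma_t+z\,df_t), &
      s=\sqrt{1-\delta^2}, & v=z\delta f_t;\\
    \text{second collar, }\delta\leq z\leq1: & \ph=z\,df_t, & s=\sqrt{1-z^2}, &
      v=zf_t.
  \end{array}\]
  Let $u$ be the family given by Proposition \ref{corrugation} with $\eta=\delta$.
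  Up to an error $\delta$, the metric induced by $\ph+du$ lies between $g/4$ and
  $4g$. Moreover, $|\ph-dv|\leq\delta$. Hence $v+u$ is a family of $3$-bilipschitz
  immersions of curvature at most $C(j)$, and it equals $f_t$ on the outer boundary.
  Its derivative is homotopic rel boundary to $\ph$, and therefore to the derivative
  of the original family. We conclude by Proposition \ref{tools}(c).
\end{proof}

\subsection{Curvature in terms of volume}

To estimate the size in terms of volume, we use some linear algebra.

\begin{lem}\label{cramer}
  Let $M$ be closed, of volume at most $V$, where $V\geq1$. Let $\beta$ be an
  $i$-form on $M$, possibly twisted by the orientation bundle, with
  $\lVert d\beta\rVert\leq B$, and let $N$ be a positive integer. Then there is a
  closed form $\mu$ representing an integral class such that
  $\lVert\beta-N\mu\rVert\leq e^{CV}$, where $C=C(B,N)$. If $i=m-1$ and $\beta$ is
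  untwisted, the bound improves to $CV$.
\end{lem}
\begin{proof}
  Let $w$ be the cochain of integrals of $\beta$ over the $i$-simplices. Its
  coboundary is bounded. The coboundary matrix has at most $CV$ rows, each with at
  most $m+1$ nonzero entries, all equal to $\pm1$. By Hadamard's inequality, its
  minors are at most $e^{CV}$.

  Choose a set $S$ of $i$-simplices which indexes a basis of the column space. For
  each $\Delta\notin S$, Cramer's rule gives an integral cocycle supported on
  $S\cup\{\Delta\}$ whose value on $\Delta$ is nonzero and at most $e^{CV}$. By
  subtracting $N$ times an integer combination $z$ of these cocycles, we make $w$ at
  most $Ne^{CV}$ off $S$. The values on $S$ are determined by these and by the
  coboundary, so by Cramer's rule they are exponentially bounded too.

  If $i=m-1$, take $S$ to be a spanning tree of the dual graph. If $M$ is
  non-orientable, add one edge which closes an orientation-reversing loop. The
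  cocycles can then be chosen with value at most $2$ on $\Delta$, so $w-Nz$ is
  bounded off $S$. Orient the $m$-simplices coherently along the tree. Summing the
  coboundary over all of them bounds the value on the extra edge by $CV$. Summing
  over one side of a tree edge then does the same for that edge.

  Now build a form $\beta'$ which on each $i$-simplex is the constant multiple of the
  volume form with integral given by $w-Nz$. Extend it over higher simplices as a
  primitive of $d\beta$, using Proposition \ref{tools}(d). It satisfies the required
  bound, and $\mu=(\beta-\beta')/N$ is closed and represents $z$.
\end{proof}

\begin{thm}\label{growth}
  \begin{enumerate}[(i)]
  \item For odd $c$, the function $K_{m,c}(V)$ is bounded if $m\leq2c+1$, is
    $\Theta(V^{1/(m-1)})$ if $m=2c+2$, and is $e^{\Theta(V)}$ if $m\geq2c+3$.
  \item For even $c$, it is bounded if $m<c+\alpha(m)$, is at most $e^{O(V)}$ if
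    $m\leq2c-1$, and is at least $e^{\Omega(V)}$ if $m\geq c+2\log_2c+5$.
  \end{enumerate}
\end{thm}
\begin{proof}
  For the upper bounds, we start with any smooth section $\sigma$ of $E$. By Theorem
  \ref{main}(iii), it is enough to change it to one whose system through degree $m-1$
  is equivalent to a small one. For the lower bounds we use \eqref{lower}. Our
  examples have uniformly bounded curvature and injectivity radius, so that a fixed
  dilation gives them bounded geometry.

  \subsubsection*{Upper bounds in odd codimension}
  The relevant forms are the $T_k$ with $2c+1\leq4k-1\leq m-1$. If $m\leq2c+1$ there
  are none, and we are done.

  Otherwise, fix such a $k$. Let $Y$ be a finite $(m+1)$-skeleton of $K(\Z,4k-1)$,
  with fundamental class $\iota$. The Pontryagin character shows that
  $\gamma\mapsto[\gamma^*x]$ gives an isomorphism
  $[Y,SO]\otimes\mathbb Q\cong\bigoplus_iH^{4i-1}(Y;\mathbb Q)$. So some map
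  $Y\to SO$ pulls $x$ back to $N\iota$, for a positive integer $N$ depending only on
  $m$ and $k$. Every class $z\in H^{4k-1}(M;\Z)$ is pulled back from $\iota$, and
  every map $M\to SO$ deforms into $SO(n)$. Hence $Nz=[\gamma^*x]$ for some smooth
  $\gamma:M\to SO(n)$.

  By Lemma \ref{invariance}(ii), replacing $\sigma$ by $\gamma\sigma$ adds $Nz$ to
  $\sigma^*T_k$ and leaves the forms of lower degree alone, modulo exact forms. We
  do this for each $k$ in increasing order, choosing $z$ by Lemma \ref{cramer}. The
  resulting size is at most $e^{CV}$. If $m=2c+2$, the only form has degree $m-1$,
  and the size is at most $CV^{1/(m-1)}$.

  \subsubsection*{Upper bounds in even codimension}
  By Cohen's theorem \cite{Cohen}, every closed $m$-manifold immerses in
  $\R^{2m-\alpha(m)}$. If $m<c+\alpha(m)$, then $M$ immerses in the odd codimension
  $c-1\geq m-\alpha(m)\geq(m-1)/2$, and the previous case applies.

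  Now let $m\leq2c-1$. The only relevant form is $e$, and we may assume that $c<m$.
  The fiber $\St$ is $(c-1)$-connected, with $\pi_c(\St)=\Z$ twisted by the
  orientation of $M$. Use $\sigma$ as a base section and apply
  $\Omega^\infty\Sigma^\infty$ to each fiber. By the Freudenthal theorem, every
  section of the new bundle deforms into $E$. The homotopy classes of its sections
  form a twisted cohomology group \cite{CJ}. In the Atiyah--Hirzebruch spectral
  sequence, the differentials on $H^c(M;\pi_c(\St))$ land in subquotients of
  $H^{q+1}(M;\pi_q(\St))$ for $c<q<m$. These groups $\pi_q(\St)$ are stable, and they
  are finite by Lemma \ref{fiber}.

  Let $N$ be the product of their orders. Then every element of
  $N\cdot H^c(M;\pi_c(\St))$ is the primary difference between $\sigma$ and some
  section. The real Euler classes of two sections differ by the image under $h_c$ of
  their primary difference. Thus we can change the Euler class by a fixed nonzero
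  integer multiple of any integral class, and Lemma \ref{cramer} gives the bound
  $e^{CV}$.

  \subsubsection*{Lower bounds in odd codimension}
  Let $k=(c+1)/2$. There is a closed oriented almost parallelizable $4k$-manifold $P$
  with $\bar p_k[P]\neq0$ \cite{MK}. The manifold $P\mathbin{\#}-P$ bounds the product
  of an interval with a punctured $P$, so it is stably parallelizable. The examples
  below are therefore stably parallelizable, and they immerse in every positive
  codimension.

  For $m=4k$, take the connected sum of a chain of $R$ copies of $P$ followed by $R$
  copies of $-P$. Its volume is $O(R)$. For any immersion $f$, Stokes' theorem shows
  that the integral of $\sigma_f^*T_k$ over the middle neck is $\pm R\,\bar p_k[P]$.
  Hence $1+\kappa[f]\geq R^{1/(m-1)}/C$.

  For exponential bounds we use the flat metrics
  \[g_h=e^{2h}du^2+e^{-2h}dv^2\]
  on $\mathbb T^2=\R^2/\Z^2$, where $u,v$ are orthonormal eigencoordinates of
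  $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. This matrix acts on the
  family $g_h$ by a translation of $h$. Therefore the metrics $dt^2+g_{h(t)}$ have
  uniformly bounded curvature and injectivity radius as long as $|h'|,|h''|\leq1$.

  For $m>4k$, let
  \[M=(\mathbb T^{4k}\mathbin{\#}P\mathbin{\#}-P)\times\mathbb T^{m-4k}.\]
  Use coordinates $t,t_1,\ldots,t_{4k-1}$ on the first torus and
  $t_{4k},\ldots,t_{m-1}$ on the second. Attach $P$ and $-P$ near different values of
  $t$, and fix a product metric which is flat away from them. They are separated by
  two flat cylinders $\mathbb T^{m-1}\times I$. Lengthen each cylinder to length
  $O(R)$, and give the $(t_{4k-1},t_{4k})$-torus the metric $g_{h(t)}$, where $h$
  rises from $0$ to $R$ and returns to $0$. The total volume is $O(R)$.

  Each cylinder is the product of a $3$-manifold and a flat torus, so $\bar p_k$
  vanishes on it. Thus for any immersion $f$, the form $\sigma_f^*T_k$ is closed on
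  both cylinders, and defines classes $z_\pm\in H^{4k-1}(\mathbb T^{m-1};\R)$. Between
  the cylinders, $\bar p_k$ is pulled back from the first factor of $M$. By Stokes'
  theorem,
  \[z_+-z_-=\pm\bar p_k[P]\,[dt_1\wedge\cdots\wedge dt_{4k-1}].\]
  Since $dt_{4k-1}$ has a nonzero $dv$ component, this constant form has norm at least
  $e^R/C$ on the slices where $h=R$. By averaging over translations, no closed form
  on a flat torus has smaller norm than the constant form in its class. So
  $\lVert\sigma_f^*T_k\rVert\geq e^R/C$, as required.

  \subsubsection*{Lower bounds in even codimension}
  Write $c/2-1=\sum_{i=1}^l(2^{a_i}-1)$ with $a_i\geq1$. In the greedy expansion only
  the last term can be repeated, so we may take $l\leq\log_2c$. Let
  $Y=\prod_i\mathbb CP^{2^{a_i}-1}$, which has dimension $c-2$, and let $H_i$ be the
  hyperplane bundles of its factors.

  Give $\mathbb T^4$ coordinates $t,t_0,t_1,t_2$. Let $\xi$ be the flat $SO(3)$-bundle
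  whose holonomies along $t_0$ and $t_1$ are half-turns about perpendicular axes, and
  whose other holonomies are trivial. It is pulled back from the $(t_0,t_1)$-torus
  $\Sigma$, where $w_2(\xi)\neq0$. Let $M$ be the unit sphere bundle of
  \[\xi\oplus H_1\oplus\cdots\oplus H_l\oplus\R^q\]
  over $\mathbb T^4\times Y$. Its dimension is $c+2l+q+4$, which equals $m$ for some
  $q\geq1$. The trivial summand gives a parallel section $\mathbb T^4\times Y\to M$.

  The stable tangent bundle of $M$ is $\xi\oplus\bigoplus_i(2^{a_i}+1)H_i$. It is
  pulled back from the $c$-dimensional complex $\Sigma\times Y$. So the stable normal
  bundle has a representative of rank $c$, and $M$ immerses in $\R^{m+c}$. Since
  $w_2(H_i)^{2^{a_i}}=0$, the total normal Stiefel--Whitney class is
  \[\bar w=(1+w_2(\xi))\prod_i(1+w_2(H_i))^{-1}.\]
  This is nonzero on $\Sigma\times Y$. Therefore the Euler class of every immersion
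  $f$ of codimension $c$ is odd on $\Sigma\times Y$.

  Give $\mathbb T^4$ the metric $dt^2+dt_0^2+g_{h(t)}$, where the $t$-circle has length
  $O(R)$ and $h$ takes both of the values $\pm R$. Give $M$ the metric defined by the
  flat connection on $\xi$ and fixed connections on the $H_i$. Over a small ball in
  $\mathbb T^4$, it is a product with a fixed compact manifold. So its geometry is
  uniformly bounded and its volume is $O(R)$.

  For each $t$, integrate $\sigma_f^*e$ over the product of the $t_0$-circle and $Y$.
  This gives a closed $1$-form on $(\mathbb T^2,g_{h(t)})$ of norm at most
  $C\lVert\sigma_f^*e\rVert$. Its class is integral, nonzero and independent of $t$.
  One of its $du$ and $dv$ components is therefore at least $1/\sqrt2$ in absolute
  value. Taking $h=R$ or $h=-R$, we get $\lVert\sigma_f^*e\rVert\geq e^R/C$.
\end{proof}

\section{Corrugating a bundle map}

It remains to prove the geometric statement used above. It is one stage of the
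Nash--Kuiper construction, applied to a bundle map which is merely Lipschitz and
need not be a derivative. For a bundle map $\ph:TM\to\R^n$, write $\ph^*g_0$ for the
pullback of the Euclidean metric.

\begin{prop}\label{corrugation}
  Let $D$ be a compact disk or a point, and let $s:D\to[0,1]$ be continuous. Let
  $\ph_t:TM\to\R^n$, $t\in D$, be a continuous family of Lipschitz monomorphisms with
  $|\ph_t|,|\ph_t^{-1}|,|\nabla\ph_t|\leq B$. For every $\eta>0$ there is a continuous
  family of smooth maps $u_t:M\to\R^n$ such that:
  \begin{enumerate}[(i)]
  \item $|du_t|+|\nabla du_t|\leq C(B,\eta)$;
  \item $|(\ph_t+du_t)^*g_0-\ph_t^*g_0-s(t)^2g|\leq\eta$;
  \item $u_t=0$ when $s(t)=0$, and the family $\ph_t+du_t$ is homotopic to $\ph_t$
    through monomorphisms, relative to the set where $s=0$.
  \end{enumerate}
\end{prop}
\begin{proof}
  We suppress $t$ from the notation. Cover $M$ by charts as in Proposition
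  \ref{tools}(a), centered at the points of a net. Choose uniformly Lipschitz functions
  $\chi\geq0$, supported in the concentric balls of half the radius, with
  $\sum\chi^2=1$. If the charts are close enough to Euclidean, then
  \[\Bigl|\,g-\sum_{\text{charts}}\ \sum_\ell\chi^2d\ell^2\Bigr|\leq\eta/2,\]
  where $\ell$ runs over the coordinate functions of a chart. By bounded geometry, the
  charts fall into $C(\eta)$ families, each consisting of disjoint balls.

  We add the terms $\rho^2d\ell^2$, where $\rho=s\chi$, to the induced metric. All the
  charts in one family can be treated at once, so there are $C(\eta)$ steps. It is
  therefore enough to add one term, with an arbitrarily small prescribed error, and
  with bounds which depend only on that error and on the bounds for the current $\ph$.
  If the errors are small enough, the bundle maps stay uniformly injective throughout.

  \subsubsection*{The loops}
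  Work in one chart. Let $w$ be the vector in the image of $\ph$ such that
  $\langle w,\ph(v)\rangle=d\ell(v)$ for all $v$. We also need a unit vector field
  $\mathbf n$ normal to the image of $\ph$. Choose it at the center, continuously over
  the contractible space $D$. Carry it to a point $z$ by projecting successively to the
  normal spaces at $z/N,2z/N,\ldots,z$ and normalizing. For $N$ large in terms of the
  bounds on $\ph$, this defines a field with bounded Lipschitz constant.

  We use Kuiper's loops in the form given in \cite{CDS}. The Bessel function
  $J_0(\beta)$ is the mean of $\cos(\beta\cos\vartheta)$ over $\vartheta\in\R/2\pi\Z$.
  It decreases from a nondegenerate maximum $J_0(0)=1$ to its first zero. Hence the
  equation $J_0(\beta)=(1+\tau^2)^{-1/2}$ defines a smooth function $\beta(\tau)$ for
  $\tau\geq0$, with $\beta(0)=0$. Put $\tau=\rho|w|$ and $\beta=\beta(\tau)$, and set
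  \[\Gamma(z,\vartheta)=\frac1{|w|}\left[
    \bigl(\sqrt{1+\tau^2}\cos(\beta\cos\vartheta)-1\bigr)\frac w{|w|}
    +\sqrt{1+\tau^2}\sin(\beta\cos\vartheta)\,\mathbf n\right].\]
  This has mean zero in $\vartheta$, vanishes where $\rho$ does, and has bounded
  Lipschitz constant. For every $\vartheta$,
  \begin{equation}\label{loop}
    (\ph+\Gamma\,d\ell)^*g_0=\ph^*g_0+\frac{\tau^2}{|w|^2}\,d\ell^2
    =\ph^*g_0+\rho^2d\ell^2.
  \end{equation}

  \subsubsection*{The corrugation}
  Mollify $\Gamma$ in $z$ at a small scale. We obtain $\tilde\Gamma$, which is uniformly
  close to $\Gamma$, still has mean zero and support inside the chart, and has bounded
  derivatives up to order two. For a large number $\Lambda$, let
  \[u(z)=\frac1\Lambda\int_0^{\Lambda\ell(z)}\tilde\Gamma(z,\vartheta)\,d\vartheta.\]
  Since $\tilde\Gamma$ has mean zero, the integral is periodic in its upper limit, and
  \[du=\tilde\Gamma(z,\Lambda\ell)\,d\ell+O(1/\Lambda).\]
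  Choose first the scale of mollification and then $\Lambda$, so that $du$ is as close
  as we need to $\Gamma(z,\Lambda\ell)\,d\ell$. These choices depend only on the
  prescribed error and the bounds on $\ph$, and hence so does the $C^2$ norm of $u$. By
  \eqref{loop}, $\ph+du$ induces the required metric up to that error.

  Finally, $\ph+du$ is joined to $\ph+\Gamma\,d\ell$ by a short linear homotopy. Scaling
  $\rho$ down to zero joins the latter to $\ph$, through monomorphisms by \eqref{loop}.
  All of this is continuous in $t$ and constant where $s=0$. The sum of the maps $u$
  over all steps is the required $u_t$.
\end{proof}

\end{document}
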